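\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bU}{\mathbf U}
\newcommand{\bB}{\mathbf B}
\newcommand{\bK}{\mathbf K}
\newcommand{\bN}{\mathbf N}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\oB}{\overline{\mathbf B}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\sR}{\mathsf R}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\begin{center}
{\Large\bfseries\textsc{Cohomological finiteness of pro-$p$ groups\\[2mm] from Kac-Moody theory}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
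\end{center}

\bigskip\hrule\medskip

{\small\noindent{\bf Abstract:}
Let $\Gamma$ be the pro-$p$ Sylow subgroup of the algebraic completion of a Kac-Moody group over $\F_q$. Capdeboscq and R\'emy computed its first homology group when $p$ exceeds the off-diagonal entries of the Cartan matrix in absolute value, and asked about the higher ones. Under the same assumption we prove that, for every $n$, the group $\Gamma$ is of type ${\rm FP}_n$ once $q$ is large enough, and that its cohomology in degree $n$ comes from the underlying group scheme. We deduce a detection theorem, a vanishing theorem and a congruence subgroup property. The condition on $q$ cannot be removed.

\smallskip\noindent{\bf AMS classification (2020):} 17B67, 20E18, 20G10, 20G44, 20J06.}

\medskip\hrule

\tableofcontents

\section*{Introduction}

The subject of this paper is the mod $p$ cohomology of the compact open subgroups of complete Kac-Moody groups. Let $A=[a_{ij}]_{i,j\in I}$ be a generalized Cartan matrix, not necessarily symmetrizable, and let $M_A=\max_{i\ne j}|a_{ij}|$. Over a finite field $\F_q$ of characteristic $p$, the construction of Mathieu and Rousseau gives a locally compact group $G$. Its pro-$p$ Sylow subgroup $\Gamma$ is the group of $\F_q$-points of a pro-unipotent group scheme $\bU$. For untwisted affine matrices, $\Gamma$ is a pro-$p$ Sylow subgroup of a Chevalley group $\mathbf G(\F_q[[t]])$.

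Capdeboscq and R\'emy \cite{CR} computed $H_1(\Gamma,\F_p)$ for $p>M_A$ and deduced that $\Gamma$ is finitely generated. In \cite[2.3]{CR} they proposed the study of the higher homology groups, and asked whether cohomological finiteness depends on the Lie-theoretic data and on the ground field. Our main result treats all degrees, under their hypothesis on $p$.

\medskip\noindent
\emph{\textbf{Theorem 1}} --- \emph{For every $A$ and every $n\ge1$ there is a constant $q_0$ with the following property. If $p>M_A$ and $q\ge q_0$, then $\Gamma$ is of type ${\rm FP}_n$, and the restriction map $H^n(\bU,\overline\F_p)\to H^n(\Gamma,\overline\F_p)$ is surjective.}

\medskip
Theorem \ref{main} is a sharper statement. It covers both large primes and large powers of a fixed prime, but we have not made $q_0$ explicit. The property ${\rm FP}_n$ passes to all compact open subgroups of $G$, for instance to ${\rm SL}_d(\F_q[[t]])$ with $d\geq 3$.

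The earlier results known to us beyond degree one concern affine type and degree two, and they rest on the congruence subgroup property of arithmetic groups. Lubotzky \cite{Lub} used it to obtain profinite presentations. Capdeboscq, Lubotzky and R\'emy \cite{CLR} used it to bound $\dim H^2(\Gamma,\F_p)$ when $\mathbf G$ has rank at least $3$ and $q\ge16$. Here the implication goes in the other direction.

\medskip\noindent
\emph{\textbf{Theorem 2}} --- \emph{Assume that $p>M_A$ and that $q$ is large enough in terms of $A$ and $n\geq1$.}
\begin{itemize}
\item[(i)] \emph{$H^n(\Gamma,\F_p)$ is the inverse limit of the groups $H^n(\Gamma_J,\F_p)$, where $\Gamma_J$ runs over the standard Levi subgroups of $\Gamma$ of rank at most $n$.}
\item[(ii)] \emph{If $A$ is $2$-spherical, then $\Gamma$ is the full pro-$p$ completion of the subgroup generated by the positive real root groups.}
\item[(iii)] \emph{$H^n(G,\F_p)=0$.}
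\end{itemize}

\medskip
Part (ii) says that the pro-$p$-complete group of Capdeboscq and Rumynin \cite{CRu} agrees with $G$ in these cases. For non-$2$-spherical matrices the two completions can differ \cite[4.2]{CR}. Related questions over $\mathbf Q$ are studied by Caprace and Marquis \cite{CM}. Part (iii) is an analogue of Quillen's vanishing theorem for finite groups of Lie type \cite{Qui}. Our last result shows that finiteness does depend on the ground field.

\medskip\noindent
\emph{\textbf{Theorem 3}} --- \emph{For every prime $p$ there is a matrix $A$ with $M_A<p$ such that $\bU(\F_p)$ is finitely generated but not finitely presented.}

\medskip
Theorem 1 is modelled on the generic cohomology theorem of Cline, Parshall, Scott and van der Kallen \cite{CPSK}. Their estimates involve the highest root, which is not available here. We show instead that a class in $H^n(\bU)$ has a degree with boundedly many non-zero base $p$ digits, and that $H^n(\bU)$ splits as a tensor product across any long gap between these digits. We compute $H^*(\Gamma)$ through the Lang map, an idea taken from Bendel, Nakano and Pillen \cite{BNP}. A gap then lets us compare the resulting complex with one whose cohomology is $H^*(\bU)$.

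\medskip
\textbf{Structure of the paper.}
Section 1 sets up notation. Section 2 proves a vanishing theorem for $H^*(\bU)$, starting from Mathieu's character formula. Section 3 establishes the tensor product decomposition. Section 4 proves Theorem 1. Section 5 contains Theorems 2 and 3 and some questions.

\medskip
\textbf{Conventions.}
We put $k=\overline\F_p$ and $q=p^r$. Cohomology of topological groups is continuous. Modules and cohomology for group schemes are rational \cite{Jan}. A pro-$p$ group is of type ${\rm FP}_n$ if and only if its cohomology with coefficients in $\F_p$ is finite in degrees at most $n$, and this property is a commensurability invariant \cite{SW}.

\section{Unipotent Kac-Moody group schemes}

This section recalls known material, for which we refer to \cite[\S\S2--3]{Rou} and \cite[Chapter 8]{MarB}, and introduces an asymptotic notation.

\subsection{The group schemes}\label{groups}

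Let $\mathfrak g$ be the Kac-Moody algebra defined by the Chevalley and Serre relations, with generators $e_i,f_i$. We write $Q=\bigoplus\Z\alpha_i$ and $Q_+=\sum\mathbf N\alpha_i$, with $\langle\alpha_j,\alpha_i^\vee\rangle=a_{ij}$. The divided powers $e_i^{(n)}$ and $f_i^{(n)}$ generate two rings. Extending scalars to $k$ gives Hopf algebras $\cU^+$ and $\cU^-$.

The graded dual $\cO$ of $\cU^+$ is a $Q_+$-graded polynomial algebra, and $\bU={\rm Spec}\,\cO$. This group scheme is an inverse limit of smooth connected unipotent groups defined over $\F_p$, and $\Gamma=\bU(\F_q)$. Let $F$ be its Frobenius endomorphism and $\bK_b=\ker F^b$. We put $\bK_\infty=\bU$. Let $T$ be the torus with character group $Q$, and let $\bB=T\ltimes\bU$. We use three facts.

\begin{itemize}
\item[(U1)] For $J\subset I$, the group $\bU_J$ of the submatrix $A_J$ is a subgroup of $\bU$. Projecting $\cO$ onto the degrees supported in $J$ defines a retraction $\pi_J:\bU\to\bU_J$. We put $\Gamma_J=\bU_J(\F_q)$.
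\item[(U2)] We have $\bU=\bN_i\rtimes\bU_i$ with $\bU_i\cong\mathbb G_a$. The reductive group $\bL_i$ with maximal torus $T$ and roots $\pm\alpha_i$ acts on $\bN_i$, and $\bP_i=\bN_i\rtimes\bL_i$ contains $\bB$. In particular the degrees of $k[\bN_i]$ lie in $Q_+\cap s_iQ_+$.
\item[(U3)] If $p>M_A$, the $e_i$ generate the Lie algebra of $\bK_1$ (see \cite[6.11]{Rou} and \cite[Proposition D]{Mar}). Filtering $\bK_b$ by the smaller Frobenius kernels, we see that all degrees of $H^1(\bK_b,k)$ have height at most $p^{b-1}$.
\end{itemize}

\subsection{Algebraic cohomology}

Let $k_\gamma$ be the one-dimensional $\bB$-module of weight $\gamma$. A function or a cohomology class of \emph{degree} $\gamma$ has $T$-weight $-\gamma$. Put
$$E^j_\gamma=H^j(\bU,k)_\gamma=H^j(\bB,k_\gamma)=\Tor_j^{\cU^+}(k,k)_\gamma^* .$$
This space is finite-dimensional and vanishes unless $\gamma\in Q_+$. Also $E^*_0=k$.

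For a $\bB$-module $Y$ we have $H^*(\bB,Y)=H^*(\bP_i,R\Ind_\bB^{\bP_i}Y)$. For a $\bP_i$-module, the cohomology groups of $\bP_i$ and $\bB$ agree \cite[I.4, II.4]{Jan}.

Call a $T\bU_i$-module \emph{positive} if it is filtered by modules $V\otimes k_\gamma$, where $V$ is an $\bL_i$-module and $\langle\gamma,\alpha_i^\vee\rangle>0$.

\begin{Lemma}\label{rankone}
{\rm(i)} A positive module has no non-zero $T\bU_i$-invariant vector.

{\rm(ii)} If $c=\langle\gamma,\alpha_i^\vee\rangle>0$ and $E^j_\gamma\ne0$, then $E^{j-1}_{\gamma-t\alpha_i}\ne0$ for some $0<t<c$.
\end{Lemma}

\begin{proof}
The $\bU_i$-invariant vectors of an $\bL_i$-module have dominant weights. This gives (i). For (ii), the complex $R\Ind_\bB^{\bP_i}k_\gamma$ is concentrated in cohomological degree one, with weights $\gamma-t\alpha_i$ for $0<t<c$ \cite[II.5.2]{Jan}.
\end{proof}

\subsection{Orders of magnitude}\label{asym}

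We need estimates that are uniform in $p$ and $q$. In Sections 3 and 4, the matrix $A$ and the cohomological degrees are fixed. All other data, including $p$, are \emph{sequences}, and assertions are meant to hold for almost all indices with respect to a fixed non-principal ultrafilter. For non-negative quantities we write $y\succ x$ if $y/x\to\infty$. Otherwise $y=O(x)$. Let $m\ge1$. An element of $\Z$ or $Q$ is called
\begin{itemize}
\item \emph{$m$-small} if its norm is $O(m)$;
\item \emph{$m$-coarse} if it is divisible by some power $p^a\succ m$;
\item \emph{sparse} if it is a sum of a bounded number of terms $p^s$, respectively $p^s\alpha_i$.
\end{itemize}
We omit $m$ when it is clear. Small elements and coarse elements form two subgroups with trivial intersection. By sorting its terms, we see that \emph{a sparse element is the sum of a non-negative small element and a coarse element}.

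A statement proved for all sequences $x$ with values in given sets holds simultaneously for all elements of these sets. Indeed, one could otherwise select a sequence of exceptions. A module is called small, or coarse, if all its weights are. A complex is called small if each of its cohomology modules is. The selection principle lets us pass from characters to such modules and complexes by d\'evissage.

\section{Vanishing in antidominant degrees}

We prove here that $E_\gamma^*=0$ for antidominant $\gamma\neq0$. In characteristic zero this follows from the theorem of Garland and Lepowsky \cite{GL}, \cite{Kum}.

In this section we enlarge the character group of $T$ so that it contains fundamental weights. We also assume that $A$ is indecomposable and not of finite type. This is harmless: adding nodes to $A$ changes neither $E_\gamma^*$ nor the antidominance of an element $\gamma\in Q_+$.

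\subsection{Some facts on Weyl modules}

We consider weight modules for the hyperalgebra of $\mathfrak g$ over $k$. Such a module is \emph{integrable} if each vector is killed by $e_i^{(n)}$ and $f_i^{(n)}$ for all $i$ and all large $n$. For dominant $\lambda$ put $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. The Weyl module
$$V(\lambda)=\cU^-\Big/\sum_{i,\ n>\lambda_i}\cU^-f_i^{(n)}$$
is an integrable quotient of the Verma module of highest weight $\lambda$. Let $V^-(\lambda)$ be the corresponding module of lowest weight $-\lambda$.

Let $i_1,i_2,\dots$ run periodically through $I$. All words $s_{i_l}\cdots s_{i_1}$ are reduced \cite{Spe}. Put $J_0=k_\lambda$ and $J_l=(\Ind_\bB^{\bP_{i_l}}J_{l-1}^*)^*$. Then $J_l^*$ is the space of sections of a line bundle on a Demazure variety. We use the following form of Mathieu's vanishing theorem and character formula.

\begin{Thm}[\cite{Mat}]\label{mathieu}
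In any characteristic $R^1\Ind_\bB^{\bP_{i_l}}J^*_{l-1}=0$. The character of $J_l$ is that of the Demazure submodule attached to $s_{i_l}\cdots s_{i_1}$ in the complex Weyl module of highest weight $\lambda$.
\end{Thm}

As $V(\lambda)$ is a module for each $\bP_i$, Frobenius reciprocity gives a surjection $\varinjlim J_l\to V(\lambda)$. The weight multiplicities of the source are at most those of the complex Weyl module. Those of the target are at least as large, because its presentation is defined over $\Z$. Hence $V(\lambda)=\varinjlim J_l$, and its character is the same as over $\mathbf C$.

\subsection{Vanishing}

For a weight module $Y$, let $H_j^\pm(Y)$ be the zero weight space of $\Tor_j^{\cU^\pm}(k,Y)$.

\begin{Lemma}\label{kempf}
If $Y=k$ or $Y=V^-(\mu)$, then $H_j^+(Y\otimes k_\lambda)\cong H_j^+(Y\otimes V(\lambda))$.
\end{Lemma}

\begin{proof}
It suffices to compare $Y\otimes J_{l-1}$ with $Y\otimes J_l$. Put $i=i_l$. The zero weight part of the bar complex involves only finitely many weights of $Y$. So we may replace $Y$ by a finite-dimensional $\bP_i$-module, obtained by bounding the coefficients of the simple roots other than $\alpha_i$. The tensor identity and Theorem \ref{mathieu} then give
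$$H^j(\bB,Y^*\otimes J_{l-1}^*)=H^j(\bP_i,Y^*\otimes J_l^*)=H^j(\bB,Y^*\otimes J_l^*).$$
This is dual to the required isomorphism.
\end{proof}

\begin{Prop}\label{symm}
For every integrable module $Y$ we have $H_j^+(Y)\cong H_j^-(Y)$.
\end{Prop}

\begin{proof}
We have $H_0^+=H_0^-$ on integrable modules, since both functors take coinvariants under all the groups $\bL_i$. It is therefore enough to show that $Y$ is a quotient of a direct sum of integrable modules that are acyclic for both functors. We use the modules $P=V^-(\mu)\otimes V(\lambda)$, as in Lusztig's construction \cite[23.3]{Lus}.

Fix $y\in Y$ of weight $\nu$. Take $\lambda,\mu$ with $\lambda-\mu=\nu$ and all $\lambda_i,\mu_i$ large. By Lemma \ref{kempf}, $H_j^+(P)=H_j^+(V^-(\mu)\otimes k_\lambda)$. In the degrees that contribute to weight zero, $V^-(\mu)\otimes k_\lambda$ agrees with the free module $\cU^+\otimes k_\nu$. So $H_j^+(P)=0$ for $j>0$. By symmetry $H_j^-(P)=0$ for $j>0$.

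Let $v^-$ and $v$ be the extremal generators. As $e_i^{(n)}y=0$ for $n>\mu_i$, there is a $\cU^+$-linear map $V^-(\mu)\otimes k_\lambda\to Y$ sending $v^-\otimes v$ to $y$. By the tensor identity it extends to the tensor product of $V^-(\mu)$ with the Verma module. The span of the vectors $f_i^{(n)}v$ with $n>\lambda_i$ is stable under $\cU^+$. Hence the kernel of the projection from this tensor product to $P$ is generated by the vectors $v^-\otimes f_i^{(n)}v=f_i^{(n)}(v^-\otimes v)$. These map to $f_i^{(n)}y=0$. So $y$ lies in the image of $P$.
\end{proof}

\begin{Thm}\label{vanish}
If $\gamma\ne0$ and $E^j_\gamma\ne0$, then $\langle\gamma,\alpha_i^\vee\rangle>0$ for some $i$. Moreover $\gamma$ involves at most $j$ simple roots.
\end{Thm}

\begin{proof}
Suppose that $\gamma\in Q_+\setminus\{0\}$ and that $\lambda=-\gamma$ is dominant. Then
$$(E^j_\gamma)^*=H_j^+(k_\lambda)\cong H_j^+(V(\lambda))\cong H_j^-(V(\lambda)).$$
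The last space vanishes, because $(\cU^-)^{\otimes j}\otimes V(\lambda)$ has no weight zero. The second assertion follows from the first and Lemma \ref{rankone}(ii), by induction on $j$.
\end{proof}

\section{Separation of scales}

The conventions of \ref{asym} are now in force. No assumption on $p$ is needed in this section. We write $D^{\ge n}$ for the complexes of modules whose cohomology vanishes in degrees less than $n$. A complex $Y$ is \emph{acyclic} if $H^*(\bB,Y)=0$.

\subsection{The additive group}

Fix $i$ and put $\alpha=\alpha_i$, $\bN=\bN_i$ and $Z=\ker(\alpha:T\to\mathbb G_m)$. Then $\oB=\bB/Z\bN$ is isomorphic to $\mathbb G_m\ltimes\mathbb G_a$, and its weights are the multiples of $\alpha$.

\begin{Lemma}\label{Ga}
Let $j$ be fixed.

{\rm(i)} The degrees of $H^j(\mathbb G_a,k)$ are sparse.

{\rm(ii)} If $Y\in D^{\ge0}$ is a small complex of $\oB$-modules with $H^*(\oB,Y)=0$, and $V$ is a coarse $\oB$-module, then $H^j(\oB,Y\otimes V)=0$.

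{\rm(iii)} If $V$ is $1$-coarse, then $F^*:H^j(\oB,V)\to H^j(\oB,F^*V)$ is bijective.
\end{Lemma}

\begin{proof}
For odd $p$, the ring $H^*(\mathbb G_a,k)$ is free graded-commutative on classes $x_s\in H^1$ ($s\ge0$) and $y_s\in H^2$ ($s\ge1$) of degree $p^s\alpha$. For $p=2$ it is polynomial on the $x_s$. The map $F^*$ raises $s$ by one \cite[I.4.27]{Jan}. This gives (i).

A monomial of bounded length factors uniquely into a monomial in the variables with $p^s=O(m)$ and a monomial in the others. So the cup product $H^*(\oB,Y)\otimes H^*(\oB,V)\to H^*(\oB,Y\otimes V)$ is bijective in each fixed degree when $Y$ is a small character and $V$ is a coarse one. D\'evissage gives (ii).

A monomial of bounded length and $p$-coarse degree involves only variables with $s\ge2$, so it lies in the image of $F^*$. This gives (iii) for characters, and hence in general.
\end{proof}

For a complex $Y\in D^{\ge0}$ of $\bB$-modules, put $\sR Y=RH^0(Z\bN,Y)$. This is a complex of $\oB$-modules, which we also regard as $\bB$-modules. Let $Y^\sharp\in D^{\ge0}$ be the cone of the natural map $\sR Y\to Y$. We have $\sR k=k$ and $H^*(\bB,Y)=H^*(\oB,\sR Y)$. If $Y'$ is a complex of $\oB$-modules, then $\sR(Y'\otimes Y)=Y'\otimes\sR Y$. In particular $\sR(Y^\sharp)=0$. Further,
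$$H^j(\sR k_\lambda)=V^j_\lambda\otimes k_\lambda,\qquad\text{where}\quad V^j_\lambda=\bigoplus_{u\in\Z}H^j(\bN,k)_{\lambda+u\alpha}$$
is an $\bL_i$-module. By (U2), its degrees have norm $O(\|\lambda\|)$. So $\sR Y$ and $Y^\sharp$ are small whenever $Y$ is. Finally,
\begin{equation}\label{cone}
\sR(k_\gamma^\sharp\otimes k_\lambda)={\rm cone}\bigl(\sR k_\gamma\otimes\sR k_\lambda\to\sR k_{\gamma+\lambda}\bigr).
\end{equation}
On cohomology, the map in \eqref{cone} is the $\bL_i$-linear cup product $V^*_\gamma\otimes V^*_\lambda\to V^*_{\gamma+\lambda}$, twisted by $k_{\gamma+\lambda}$.

\subsection{The induction}

\begin{Thm}\label{sep}
The following statements hold for every $n$.
\begin{itemize}
\item[$({\rm S}_n)$] For $j<n$, the degrees of $E^j$ are sparse.
\item[$({\rm F}_n)$] For every $m$, every $m$-small acyclic $Y\in D^{\ge0}$ and every $m$-coarse $\lambda\in Q$, we have $H^j(\bB,Y\otimes k_\lambda)=0$ for $j<n$.
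\end{itemize}
\end{Thm}

There is nothing to prove for $n=0$. We assume $({\rm S}_n)$ and $({\rm F}_n)$. The next three lemmas transfer this information to $\bN$, for each $i$. We then return to $\bU$ and gain one degree.

\begin{Lemma}\label{L1}
If $Y\in D^{\ge0}$ is small, $\sR Y=0$ and $\lambda$ is coarse, then $\sR(Y\otimes k_\lambda)\in D^{\ge n}$.
\end{Lemma}

\begin{proof}
Otherwise the lowest non-zero cohomology module has a $\mathbb G_a$-invariant weight vector. So $H^j(\bB,Y\otimes k_{\lambda+u\alpha})\ne0$ for some $u$ and some $j<n$. By $({\rm S}_n)$, the sum of $\lambda+u\alpha$ and a small weight is sparse. Hence $u=u'+u''$ with $u'$ small and $u''$ coarse. Now $Y\otimes k_{u'\alpha}$ is small and acyclic, and $\lambda+u''\alpha$ is coarse. This contradicts $({\rm F}_n)$.
\end{proof}

\begin{Lemma}\label{L2}
If $\lambda$ is $m$-coarse and $j<n$, then $V^j_\lambda$ is $m$-coarse.
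\end{Lemma}

\begin{proof}
Take the least $j$ for which this fails for some $m$ and $\lambda$. Let $p^s$ be the largest power of $p$ dividing all $u$ such that $\lambda+u\alpha$ is a degree of $V^j_\lambda$. Then $p^s=O(m)$, so we may replace $m$ by $p^s$. The modules $V^{j'}_\lambda$ with $j'<j$ are coarse.

Choose $v\ne0$ in $V_\lambda^j$ of degree $\lambda+u\alpha$, with $u$ minimal subject to $p^{s+1}\nmid u$. For $t>0$, minimality shows that $e_i^{(t)}v\ne0$ forces $t\equiv u\bmod p^{s+1}$. So $v$ is killed by $e_i^{(p^{s'})}$ for all $s'\ne s$, and also by $(e_i^{(p^s)})^2$. Therefore $e_i^{(t)}v=0$ for $t\neq 0,p^s$. One of the vectors $v$ and $e_i^{(p^s)}v$ is thus a non-zero $\mathbb G_a$-invariant.

Consider this invariant in the Lyndon--Hochschild--Serre spectral sequence of $\bN\subset\bU$. Either it survives and gives a class in $E^j$, or it has a non-zero differential in a subquotient of some $H^{j+1-j'}(\mathbb G_a,V^{j'}_\lambda)$ with $j'<j$. By $({\rm S}_n)$ in the first case and Lemma \ref{Ga}(i) in the second, $u=u'+u''$ with $u'\ge0$ small and $u''$ coarse. As $u'\equiv u\bmod p^{s+1}$, we have $u'\ge p^s$.

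Write $k[\mathbb G_a]=k[x]$ and put $Y=k[x]_{\le u'}\otimes k_{u'\alpha}$. This module is small. It is acyclic, because $k[x]\otimes k_{u'\alpha}$ has no $\oB$-cohomology and the quotient by $Y$ has only negative weights. Put $\lambda'=\lambda+u''\alpha$, which is coarse. The vector $\sum_t(-1)^te_i^{(t)}v\otimes x^t$ gives a non-zero $\oB$-invariant in $Y\otimes V^j_\lambda\otimes k_{\lambda'}$. By Lemma \ref{Ga}(ii), the rows $j'<j$ of the spectral sequence for $H^*(\bB,Y\otimes k_{\lambda'})$ vanish. So $H^j(\bB,Y\otimes k_{\lambda'})\ne0$, which contradicts $({\rm F}_n)$.
\end{proof}

\begin{Lemma}\label{L3}
For $j<n$, the degrees of $H^j(\bN,k)$ are sparse.
\end{Lemma}

\begin{proof}
Let $V^j_\lambda\ne0$, where $\lambda$ does not involve $\alpha$. An invariant vector in the first non-zero module $V^{j'}_\lambda$ gives a class in $E^{j'}$. So $\lambda$ is sparse by $({\rm S}_n)$. We argue by induction on its number of terms, the case $\lambda=0$ being clear.

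Let $p^s$ be the smallest power occurring in $\lambda$. Sort the terms to write $\lambda=\lambda'+\lambda''$, with $\lambda'$ being $p^s$-small and $\lambda''$ being $p^s$-coarse. By Lemma \ref{L1} and \eqref{cone}, $V^j_\lambda$ is a quotient of $\bigoplus_{j'+j''=j}V^{j'}_{\lambda'}\otimes V^{j''}_{\lambda''}$. The second factors have sparse degrees by induction.

A degree $\delta$ of $V^{j'}_{\lambda'}$ lies in $Q_+$ and has norm $O(p^s)$. Let $p^{s'}$ be the largest power of $p$ dividing $\delta$. If $p^s\succ p^{s'}$, then $\lambda'$ is $p^{s'}$-coarse and $\delta$ is not, which contradicts Lemma \ref{L2}. So $\delta/p^{s'}$ is bounded, and $\delta$ is sparse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sep}]
First step: $({\rm S}_{n+1})$. Let $E^n_\gamma\ne0$ with $\gamma\ne0$. By Theorem \ref{vanish}, we can choose $i$ with $\langle\gamma,\alpha_i^\vee\rangle>0$. Then $V^n_\gamma\otimes k_\gamma$ is positive. So only the terms $H^{n-j}(\oB,V_\gamma^j\otimes k_\gamma)$ with $j<n$ contribute to $E_\gamma^n$. By Lemmas \ref{Ga}(i) and \ref{L3}, $\gamma$ is sparse.

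\smallskip
Second step: $({\rm F}_{n+1})$ for antidominant $\lambda$. The case $\lambda=0$ is the hypothesis on $Y$. For $\lambda\ne0$, we claim that $E^j_{\gamma+\lambda}=0$ for all small $\gamma$ and all fixed $j$. Suppose not. As $\gamma+\lambda\ne0$, Theorem \ref{vanish} gives $i$ with
$$0<\langle\gamma+\lambda,\alpha_i^\vee\rangle\le\langle\gamma,\alpha_i^\vee\rangle=O(m).$$
Lemma \ref{rankone}(ii) then gives a counterexample in degree $j-1$. The claim follows by induction on $j$, and it implies $({\rm F}_{n+1})$ by d\'evissage.

\smallskip
Third step: $({\rm F}_{n+1})$ when $\langle\lambda,\alpha_i^\vee\rangle>0$ for some $i$. This integer is coarse, so $\langle\gamma+\lambda,\alpha_i^\vee\rangle>0$ for all small $\gamma$. Using the triangle $\sR Y\to Y\to Y^\sharp$, we treat $\sR Y$ and $Y^\sharp$ separately.

The complex $\sR Y$ is small and acyclic, and
$$H^*(\bB,\sR Y\otimes k_\lambda)=H^*(\oB,\sR Y\otimes\sR k_\lambda).$$
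The modules $H^j(\sR k_\lambda)$ with $j<n$ are coarse by Lemma \ref{L2}. They contribute nothing, by Lemma \ref{Ga}(ii). The only other contribution in degree at most $n$ consists of the invariants of $H^0(\sR Y)\otimes V^n_\lambda\otimes k_\lambda$. This module is positive, so it has none.

The functor $Y\mapsto Y^\sharp$ is triangulated. So to show that $H^{j}(\bB,Y^\sharp\otimes k_\lambda)=0$ for $j\le n$, we may take $Y=k_\gamma$ with $\gamma$ small. By Lemma \ref{L1}, the complex \eqref{cone} lies in $D^{\ge n}$. Its $n$-th cohomology is an extension of a kernel by a cokernel of $\bL_i$-linear maps, twisted by $k_{\gamma+\lambda}$. It is therefore positive, and has no invariants.
\end{proof}

Lemmas \ref{L1}--\ref{L3} now hold in every fixed degree.

\begin{Cor}\label{kunneth}
If $\gamma$ is small and $\lambda$ is coarse, the cup product $E^*_\gamma\otimes E^*_\lambda\to E^*_{\gamma+\lambda}$ is bijective in each fixed degree.
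\end{Cor}

\begin{proof}
Apply $({\rm F}_n)$ to the cone of the natural map $RH^0(\bB,k_\gamma)\otimes k\to k_\gamma$. This cone lies in $D^{\ge0}$, and it is small and acyclic.
\end{proof}

\begin{Prop}\label{stab}
If $\lambda$ is $1$-coarse, then $F^*:E^j_\lambda\to E^j_{p\lambda}$ is bijective for each fixed $j$.
\end{Prop}

\begin{proof}
Let $C(\lambda)$ be the cone of $F^*:RH^0(\bB,k_\lambda)\to RH^0(\bB,k_{p\lambda})$. Suppose that $H^nC(\lambda)\ne0$ for some $1$-coarse $\lambda$, with $n$ minimal. Then $\lambda\ne0$, and Theorem \ref{vanish} gives $i$ with $\langle\lambda,\alpha_i^\vee\rangle>0$.

Let $Y$ be the cone of $F^*\sR k_\lambda\to\sR k_{p\lambda}$. Its cohomology modules are positive, and they are $p$-coarse by Lemma \ref{L2}. By Lemmas \ref{L2} and \ref{Ga}(iii), for every $1$-coarse integer $u$ and every fixed $j$ we have
$$H^jC(\lambda+u\alpha)=H^j(\oB,Y\otimes k_{pu\alpha}).$$
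An invariant weight vector in the lowest non-zero cohomology module of $Y$ has weight $-pu\alpha$ for such a $u$. So the minimality of $n$ gives $Y\in D^{\ge n}$. But then $H^nC(\lambda)=H^0(\oB,H^nY)=0$, a contradiction.
\end{proof}

\subsection{Heights and Frobenius kernels}

Put $E(b)=H^*(\bK_b,k)$ for $1\le b\le\infty$, so that $E(\infty)=E$. From now on, an integer subscript refers to the grading by height.

\begin{Prop}\label{height}
Assume that $b=\infty$ or $p^b\succ m$. The following hold in each fixed cohomological degree.
\begin{itemize}
\item[(a)] If $E(b)_h\ne0$, then $h$ is the sum of a non-negative $m$-small integer and an $m$-coarse integer.
\item[(b)] If $\ell\ge0$ is $m$-small and $t$ is $m$-coarse, the cup product $E_\ell\otimes E(b)_t\to E(b)_{\ell+t}$ is bijective.
\item[(c)] If $t$ is $m$-coarse and $s\ge0$, then $(F^s)^*:E(b)_t\to E(b+s)_{p^st}$ is bijective.
\end{itemize}
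\end{Prop}

\begin{proof}
Let $b=\infty$. A degree $\gamma$ of $E^j$ is sparse, so $\gamma=\gamma'+\gamma''$ with $\gamma'\in Q_+$ small and $\gamma''$ coarse. Taking heights gives the unique decomposition of $\hgt\gamma$ into a small and a coarse part. In particular,
\begin{equation}\label{coarseht}
\text{if $\hgt\gamma$ is coarse, then $\gamma$ is coarse.}
\end{equation}
Now (a) is clear, and (b) follows from Corollary \ref{kunneth}. Assertion (c) follows from Proposition \ref{stab}, together with \eqref{coarseht} at the scales $1$ and $p^s$.

For finite $b$, Shapiro's lemma gives $E(b)=H^*(\bU,(F^b)^*\cO)$. The coefficient module is filtered by trivial $\bU$-modules whose heights are divisible by $p^b$. So the assertions follow from the case $b=\infty$.
\end{proof}

\section{Finiteness of the cohomology}

We assume from now on that $p>M_A$, and we put $\Phi=F^r$.

\subsection{Two complexes}

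Let $\cC$ be the Hochschild complex of $\bU$ with coefficients in $\cO$, for the right action
$$y\cdot g=g^{-1}y\,\Phi(g)$$
of $\bU$ on itself. By Lang's theorem this action is transitive, and the stabilizer of $1$ is $\Gamma$. Shapiro's lemma, applied to the finite-dimensional quotients of $\bU$, gives $H^*(\cC)=H^*(\Gamma,k)$.

A cochain is a polynomial in $y$ and in variables $g_1,g_2,\dots$. If it has height $\mu$ in $y$ and total height $d$ in the other variables, we say that it has \emph{size} $N=d+q\mu$. Each term of the differential lowers the size by a non-negative multiple of $q-1$. The part that preserves size is the differential for the action $y\cdot g=y\Phi(g)$. Its cohomology is $E(r)$.

Let $\cD$ be the Hochschild complex of $\bU\times\bU$ with coefficients in $\cO$, for the action
$$y\cdot(g,g')=g'^{-1}y\,\Phi(g).$$
Let $\cD_b$ be the same complex for $\bU\times\bK_b$. The stabilizers of $1$ are graphs of $\Phi$. So $H^*(\cD)=E$ and $H^*(\cD_b)=E(r+b)$. In particular, every class in $H^*(\cD)$ comes from a cocycle of the first factor with constant coefficients. Pulling back a class from the second factor corresponds to applying $\Phi^*$.

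Define $\mu$ and $d$ as before, and let the \emph{order} $\ell$ be the total height in the variables $g'$. The differential preserves
$$\Theta=d+q(\mu+\ell),$$
and it does not decrease $\ell$. We write $\cD_\Theta$ for the summand with a given value of $\Theta$, and $\cD_\Theta[\ell_0,\ell_1]$ for its subquotient with $\ell_0\le\ell\le\ell_1$. We use the same notation for $\cD_b$. The subquotient of $\cD_b$ of order exactly $\ell$ has cohomology $E(r)\otimes E(b)_\ell$.

Restriction to the diagonal is a map of complexes $\Delta^*:\cD\to\cC$. It sends cochains of order $\ell$ in $\cD_\Theta$ to cochains of size $\Theta-(q-1)\ell$.

\subsection{Truncations}

\begin{Prop}\label{trunc}
If $\Theta\succ q$, $\ell_0=O(1)$ and $w\succ1$, then the map
$$H^j(\cD_\Theta[0,w])\to H^j(\cD_\Theta[0,\ell_0])$$
is zero for each fixed $j$.
\end{Prop}

\begin{proof}
We use induction on $j$. Let $b$ be maximal with $2p^{b-1}\le w$. Then $p^b\succ1$, so $\cD_\Theta[0,\ell_0]=\cD_{b,\Theta}[0,\ell_0]$.

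Let $t$ be a $1$-coarse positive integer, and put $\Theta'=\Theta-qt$. Choose $v\succ1$ such that $t$ is $v$-coarse and $p^b\succ v$. For $0\le\ell\le v$, the cup product defines a map
\begin{equation}\label{window}
\cD_{\Theta'}[0,\ell]\otimes C^*(\bK_b,k)_t\longrightarrow\cD_{b,\Theta}[t,t+\ell].
\end{equation}
It is bijective on cohomology in each fixed degree. To see this, filter by the order and apply Proposition \ref{height}(b).

Suppose in addition that $0\le\Theta'=O(q)$. For $\ell=v$, the source of \eqref{window} is $\cD_{\Theta'}\otimes C^*(\bK_b,k)_t$, and the target is the whole subcomplex of order at least $t$. The composite map to $\cD_{b,\Theta}$ induces
$$E_{\Theta'}\otimes E(b)_t\longrightarrow E(r+b)_\Theta,\qquad x\otimes x'\mapsto x\cup\Phi^*x'.$$
This is bijective in each fixed degree, by Proposition \ref{height}(c) and by Proposition \ref{height}(b) with $m=q$. Hence
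\begin{equation}\label{acyc}
H^j(\cD_{b,\Theta}[0,t-1])=0\qquad\text{if}\quad 0\le\Theta-qt=O(q).
\end{equation}

Now take a cocycle of degree $j$ in $\cD_\Theta[0,w]$. Among the cochains $\zeta\in\cD_{b,\Theta}$ that agree with it in orders at most $\ell_0$, choose one for which the lowest order $\ell_1$ occurring in $\partial\zeta$ is maximal. Then $w<\ell_1\le\infty$. We must show that $\zeta$ is a coboundary in $\cD_{b,\Theta}[0,\ell_0]$.

Suppose that $\ell_1=\infty$. We may assume that the class of $\zeta$ in $E(r+b)_\Theta$ is non-zero. Proposition \ref{height}(a) with $m=q$ gives $\Theta=\Theta'+qt$, where $0\le\Theta'=O(q)$ and $t$ is $1$-coarse. As $\Theta\succ q$, we have $t\succ1$. We conclude by \eqref{acyc}.

Suppose that $\ell_1<\infty$. By maximality, the component of order $\ell_1$ of $\partial\zeta$ has a non-zero class in $E(r)\otimes E(b)_{\ell_1}$. So $\ell_1=\ell+t$, with $0\le\ell=O(1)$ and $t$ being $1$-coarse. Moreover $t>w/2\ge p^{b-1}$. Put $\Theta'=\Theta-qt\ge0$. If $\Theta'=O(q)$, we conclude again by \eqref{acyc}, because $\zeta$ is a cocycle in orders less than $t$.

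It remains to exclude the case $\Theta'\succ q$. By (U3), $E(b)_t$ vanishes in cohomological degrees $0$ and $1$. So under \eqref{window}, the class of $\partial\zeta$ in $H^{j+1}(\cD_{b,\Theta}[t,t+v])$ involves only groups $H^{j'}(\cD_{\Theta'}[0,v])$ with $j'\le j-1$. By induction, its image in $H^{j+1}(\cD_{b,\Theta}[t,t+\ell])$ vanishes. We can therefore change $\zeta$ in orders at least $t>\ell_0$ so that its coboundary vanishes in all orders at most $\ell_1$. This contradicts maximality.
\end{proof}

This is the only place in the proof of Theorem 1 where we use $p>M_A$.

\subsection{The main theorem}

\begin{Thm}\label{main}
Let $n\ge1$. There are constants $q_0$ and $C$, depending only on $A$ and $n$, with the following property. If $p>M_A$ and $q\ge q_0$, then $H^n(\Gamma,k)$ is spanned by the restrictions of the spaces $E^n_\gamma$ such that
$$\hgt\gamma\le Cq\qquad\text{and}\qquad\langle\gamma,\alpha_i^\vee\rangle\not\equiv0\bmod(q-1)\ \text{ for some } i.$$
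In particular $H^n(\Gamma,\F_p)$ is finite.
\end{Thm}

\begin{proof}
Otherwise there is a sequence of counterexamples with $q\succ1$ and $C\succ1$. Choose a cocycle $z\in\cC^n$ whose class is outside the span in question, and whose largest size $N$ is minimal. As $\cC$ splits according to the size modulo $q-1$, we may assume that all sizes in $z$ are congruent to $N$.

By minimality, the component of size $N$ has a non-zero class in $E(r)^n_N$. By Proposition \ref{height}(a), $N=\ell_0+t$ with $0\le\ell_0=O(1)$ and $t$ being $1$-coarse. Put
$$\Theta=t+q\ell_0=N+(q-1)\ell_0 .$$
This integer is $1$-coarse. Choose $w\succ1$ such that $\Theta$ and $q$ are $w$-coarse.

Let $\cC'$ be the subquotient of $\cC$ with sizes $\Theta-(q-1)\ell$ for $0\le\ell\le w$. We claim that
$$\Delta^*:\cD_\Theta[0,w]\to\cC'$$
is bijective on cohomology in each fixed degree. Filter both complexes by $\ell$, and then by $\mu$. On the cohomology of the graded pieces, $\Delta^*$ becomes the cup product
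$$\cO_\mu\otimes E_d\otimes E_\ell\to\cO_\mu\otimes E_{d+\ell},\qquad d=\Theta-q(\mu+\ell).$$
Here $d$ is $w$-coarse and $\ell$ is $w$-small. So the claim follows from Proposition \ref{height}(b).

The cocycle $z$ defines a class in $H^n(\cC')$. Hence there is $\zeta\in\cD^n_\Theta$, which is a cocycle in orders at most $w$, such that $z-\Delta^*\zeta$ is the sum of a coboundary and of terms of size less than $N$.

If $\Theta\succ q$, Proposition \ref{trunc} shows that $\zeta$ is the sum of a coboundary and of terms of order greater than $\ell_0$. The map $\Delta^*$ sends these terms to sizes less than $N$. This contradicts the choice of $z$.

So $\Theta=O(q)$. Then $\cD_\Theta$ has no terms of order greater than $w$, and $\zeta$ is a cocycle. The class of $\Delta^*\zeta$ is therefore the restriction of a class in $E^n_\Theta$. Let $\gamma$ be a degree of $E^n$ of height $\Theta$. It is $1$-coarse by \eqref{coarseht}, and Theorem \ref{vanish} gives $i$ with $c=\langle\gamma,\alpha_i^\vee\rangle>0$. The integer $c$ is $O(q)$ and is divisible by some $p^a\succ1$. It is thus not divisible by $q-1$. Also $\hgt\gamma\le Cq$. So the class of $\Delta^*\zeta$ lies in our span. Subtracting it from the class of $z$ again contradicts the minimality of $N$.
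\end{proof}

Applying Theorem \ref{main} in the degrees $1,\dots,n$ proves Theorem 1.

\section{Applications and limitations}

We return to ordinary, non-asymptotic statements.

\subsection{Proof of Theorem 2}

(i) The endomorphisms $\pi_J$ of $\Gamma$ satisfy $\pi_J\pi_{J'}=\pi_{J\cap J'}$. They give a decomposition $H^n(\Gamma,k)=\bigoplus_{J\subset I}H_J$, in which restriction to $\Gamma_J$ is the projection onto $\bigoplus_{J'\subset J}H_{J'}$. The image of $E^n_\gamma$ lies in $H_J$, where $J$ is the support of $\gamma$. By Theorems \ref{vanish} and \ref{main}, $H_J=0$ for $|J|>n$. This is the assertion.

\smallskip
(ii) Let $U\subset\Gamma$ be generated by the positive real root groups, and let $\widehat U$ be its pro-$p$ completion. Since $A$ is $2$-spherical and $p>M_A$, the group $U$ is generated by the simple root groups \cite{AM}. By \cite[2.2]{CR}, these groups map onto a direct sum decomposition of the Frattini quotient of $\Gamma$. So $\widehat U\to\Gamma$ is surjective and induces an isomorphism on $H^1$. Let $R$ be its kernel.

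For $|J|\le2$, the group $\Gamma_J$ is a finite subgroup of $U$. By (i) with $n=2$, the map $H^2(\Gamma,\F_p)\to H^2(\widehat U,\F_p)$ is therefore injective. The five-term exact sequence gives $H^1(R,\F_p)^{\Gamma}=0$, and hence $R=1$.

\smallskip
(iii) The standard Borel subgroup of $G$ is an extension by $\Gamma$ of a finite torus of order prime to $p$. An element $\alpha_i^\vee(t)$ of this torus acts on the image of $E_\gamma^j$ by $t^{-\langle\gamma,\alpha_i^\vee\rangle}$. By Theorem \ref{main}, the Borel subgroup has no cohomology with coefficients in $\F_p$ in degrees $1\le j\le n$. The same holds for the spherical parabolic subgroups, which contain it with index prime to $p$.

These subgroups are the cell stabilizers for the action of $G$ on the Davis realization of its building. This complex is contractible and has a contractible strict fundamental domain \cite{Dav}. The equivariant spectral sequence gives $H^n(G,\F_p)=0$. \hfill$\Box$

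\medskip
For a simply connected simple Chevalley group $\mathbf G$, the same argument with the Iwahori subgroup gives $H^n(\mathbf G(\F_q[[t]]),\F_p)=0$, under the same conditions on $p$ and $q$.

\subsection{Proof of Theorem 3}

Let $A$ be the symmetric matrix on $\{1,\dots,5\}$ whose restriction to $J=\{1,2,3\}$ has type $\widetilde A_2$, and whose other non-zero off-diagonal entries are given by
$$a_{14}=-(p-1),\qquad a_{15}=a_{25}=-1 .$$
Let $A'$ be obtained from $A$ by putting $a_{45}=a_{54}=-1$. We use primes for objects attached to $A'$, and we take $q=p$. As $M_A,M_{A'}<p$, both $\Gamma$ and $\Gamma'$ are finitely generated. There are natural surjections $\cU'^+\to\cU^+$, $\mathfrak n'\to\mathfrak n$ and $\Gamma'\to\Gamma$, where $\mathfrak n$ is the graded Lie algebra of $\bU$ \cite[Theorem A]{Mar}.

Call the pair of coefficients of $\alpha_4,\alpha_5$ the \emph{level} of a degree. The map $\mathfrak n'\to\mathfrak n$ is bijective in levels $(0,0)$, $(1,0)$ and $(0,1)$. Let $K$ be its kernel in level $(1,1)$.

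\smallskip
First step: $K\cong V^-(p\omega_1+\omega_2)$ as a $\cU_J^+$-module, where the $\omega_i$ are the fundamental weights of $\widetilde A_2$.

The map $\cU'^+\to\cU^+$ is bijective on indecomposables. So the degree of a minimal generator of its kernel is a degree of $E^2$, and it involves at most two simple roots by Theorem \ref{vanish}. In level $(1,1)$, this kernel is therefore
$$\cU_J^+S\,\cU_J^+=\bigl(\ad(\cU_J^+)S\bigr)\,\cU_J^+,\qquad S=[e_4,e_5].$$
The Poincar\'e--Birkhoff--Witt theorem gives $K=\ad(\cU_J^+)S$. Thus $K$ is a quotient of $V^-(p\omega_1+\omega_2)$. Both modules have the same character as in characteristic zero, where the Weyl module is irreducible \cite[Corollary 10.4]{Kac} and $S\ne0$. So they are isomorphic.

\smallskip
Second step: the completion $\widehat K$ has infinitely many independent continuous $\Gamma_J$-invariant linear forms.

The lowest weight vector of $V^-(\omega_2)$ is killed by the $e_i^{(n)}$ with $n\ge2$. As the first Frobenius kernel is normal, this vector generates $V^-(\omega_2)$ under that kernel, which acts trivially on $F^*V^-(\omega_1)$. Hence $K$ maps onto $V^-(\omega_2)\otimes F^*V^-(\omega_1)$.

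Since $F$ is the identity on $\Gamma_J$, it suffices to show that $V^-(\omega_2)\otimes V^-(\omega_1)$ has infinite-dimensional $\cU_J^+$-coinvariants. By semicontinuity we may check this over $\mathbf C$. There the dimension of the coinvariants is the number of irreducible summands. This number is infinite, because the multiplicity spaces are Virasoro modules of central charge $4/5$ \cite[12.12]{Kac}.

\smallskip
Conclusion. Let $R=\ker(\Gamma'\to\Gamma)$. Divide $\Gamma'$ and $\Gamma$ by the normal subgroups attached to the roots whose level is not at most $(1,1)$. The first of these subgroups maps onto the second. So $R$ maps onto the kernel between the two quotients, which is the group of $\F_p$-points of $\widehat K$. The group $\Gamma'$ acts on this kernel through the adjoint action of $\Gamma_J$. Hence $H^1(R,\F_p)^{\Gamma'}$ is infinite. As $H^1(\Gamma',\F_p)$ is finite, the five-term exact sequence shows that $H^2(\Gamma,\F_p)$ is infinite. \hfill$\Box$

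\medskip
By Theorem 1, the same matrix gives a finitely presented group over $\F_{p^r}$ for all large $r$.

\subsection{Related questions}

Theorem 1 leaves open the dependence of $q_0$ on $n$. We do not know whether ${\rm SL}_d(\F_q[[t]])$ is of type ${\rm FP}_\infty$ for some fixed $q$. In indefinite type, Theorem 3 suggests that $q_0$ may have to tend to infinity with $n$.

All our results concern the algebraic completion. The pro-$p$ Sylow subgroup of the geometric completion is a quotient of $\Gamma$, and we do not address its higher cohomology. By Theorem 1, for large $q$ this quotient is finitely presented exactly when the kernel is finitely generated as a closed normal subgroup. This links the question to the Gabber--Kac simplicity problem of \cite{Mar}.

\begin{thebibliography}{CPSK}

\bibitem[AM]{AM} P.~Abramenko and B.~M\"uhlherr, \emph{Pr\'esentations de certaines $BN$-paires jumel\'ees comme sommes amalgam\'ees}, C. R. Acad. Sci. Paris S\'er. I Math. 325 (1997).

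\bibitem[BNP]{BNP} C.~Bendel, D.~Nakano and C.~Pillen, \emph{On the vanishing ranges for the cohomology of finite groups of Lie type}, Int. Math. Res. Not. (2012).

\bibitem[CLR]{CLR} I.~Capdeboscq, A.~Lubotzky and B.~R\'emy, \emph{Presentations: from Kac-Moody groups to profinite and back}, Transform. Groups 21 (2016).

\bibitem[CM]{CM} P.-E.~Caprace and T.~Marquis, \emph{Amalgams of rational unipotent groups and residual nilpotence}, arXiv:2402.14507.

\bibitem[CPSK]{CPSK} E.~Cline, B.~Parshall, L.~Scott and W.~van der Kallen, \emph{Rational and generic cohomology}, Invent. Math. 39 (1977).

\bibitem[CR]{CR} I.~Capdeboscq and B.~R\'emy, \emph{On some pro-$p$ groups from infinite-dimensional Lie theory}, Math. Z. 278 (2014); arXiv:1302.4174.

\bibitem[CRu]{CRu} I.~Capdeboscq and D.~Rumynin, \emph{Kac-Moody groups and completions}, J. Algebra 561 (2020).

\bibitem[Dav]{Dav} M.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton Univ. Press, 2008.

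\bibitem[GL]{GL} H.~Garland and J.~Lepowsky, \emph{Lie algebra homology and the Macdonald-Kac formulas}, Invent. Math. 34 (1976).

\bibitem[Jan]{Jan} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Kac]{Kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.

\bibitem[Kum]{Kum} S.~Kumar, \emph{Kac-Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.

\bibitem[Lub]{Lub} A.~Lubotzky, \emph{Finite presentations of adelic groups, the congruence kernel and cohomology of finite simple groups}, Pure Appl. Math. Q. 1 (2005).

\bibitem[Lus]{Lus} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem[Mar1]{MarB} T.~Marquis, \emph{An introduction to Kac-Moody groups over fields}, European Math. Soc., 2018.

\bibitem[Mar2]{Mar} T.~Marquis, \emph{Around the Lie correspondence for complete Kac-Moody groups and Gabber-Kac simplicity}, Ann. Inst. Fourier 69 (2019); arXiv:1509.01976.

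\bibitem[Mat]{Mat} O.~Mathieu, \emph{Formules de caract\`eres pour les alg\`ebres de Kac-Moody g\'en\'erales}, Ast\'erisque 159--160 (1988).

\bibitem[Qui]{Qui} D.~Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972).

\bibitem[Rou]{Rou} G.~Rousseau, \emph{Groupes de Kac-Moody d\'eploy\'es sur un corps local, II. Masures ordonn\'ees}, Bull. Soc. Math. France 144 (2016).

\bibitem[Spe]{Spe} D.~Speyer, \emph{Powers of Coxeter elements in infinite groups are reduced}, Proc. Amer. Math. Soc. 137 (2009).

\bibitem[SW]{SW} P.~Symonds and T.~Weigel, \emph{Cohomology of $p$-adic analytic groups}, in: New horizons in pro-$p$ groups, Birkh\"auser, 2000.

\end{thebibliography}

\end{document}
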